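# Supersonic Flow of the Boltzmann Equation past an Infinite Wedge

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the stationary hard sphere Boltzmann equation outside an infinite wedge with specularly reflecting faces, placed in a uniform stream of arbitrary Mach number $\mathcal M_\infty>1$. For a sufficiently thin wedge, we construct a nonnegative solution and prove its local uniqueness. At spatial infinity the solution converges, uniformly up to the wall, to the kinetic profiles of the two weak oblique shocks of gas dynamics. The weak attached shock is thus obtained as a hydrodynamic limit of stationary Boltzmann flows.

*Keywords:* Boltzmann equation, supersonic flow, wedge, oblique shock profile, stationary solution, hydrodynamic limit

*2020 Mathematics Subject Classification:* 35Q20; 35B40; 76J20; 76L05; 76P05.

## 1. Introduction

Supersonic flow onto a wedge is the basic example of a shock produced by a solid body, and it has been studied in depth for inviscid gases. In kinetic theory the shock has an inner structure, and no fluid description is valid within a few mean free paths of the tip. We solve the wedge problem for the Boltzmann equation and determine which shock it produces.

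We consider the boundary value problem
$$\xi\cdot\nabla F:=\xi_1\partial_{x_1}F+\xi_2\partial_{x_2}F=Q(F,F),\qquad x\in\Omega,\ \xi\in\mathbb R^3,\tag{1.1a}$$
$$F(x,\xi)=F(x,R_x\xi),\qquad x\in\partial\Omega\setminus\{0\},\tag{1.1b}$$
$$F(x,\xi)\to M_\infty(\xi)\qquad(x_1\to-\infty),\tag{1.1c}$$
in the domain
$$\Omega:=\mathbb R^2\setminus\{x_1\ge0,\ -x_1\tan\theta_2\le x_2\le x_1\tan\theta_1\}.$$
Here $R_x$ is the reflection in the face containing $x$. The operator $Q=Q^+-Q^-$ is the symmetric bilinear operator determined by
$$Q(F,F)=\int_{\mathbb R^3\times S^2}\big(F(\xi')F(\xi_*')-F(\xi)F(\xi_*)\big)|(\xi-\xi_*)\cdot\omega|\,d\xi_*d\omega,$$
with $\xi'=\xi-[(\xi-\xi_*)\cdot\omega]\omega$ and $\xi_*'=\xi+\xi_*-\xi'$. We write
$$M[\rho,\mathfrak u,T]:=\rho(2\pi T)^{-3/2}e^{-|\xi-\mathfrak u|^2/2T},\qquad M_\infty:=M[1,(U,0,0),1].$$
We fix $U$ and $q\in(0,1/2]$, and assume
$$\mathcal M_\infty:=U/\sqrt{5/3}>1,\qquad\theta_1,\theta_2\ge q\theta,\quad\text{where }\theta:=\theta_1+\theta_2>0.\tag{1.2}$$

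For the Euler equations, the stream is turned parallel to the $i$-th face by a straight shock whose inclination $\beta_i$ satisfies
$$\tan\theta_i=2\cot\beta_i\,\frac{\mathcal M_\infty^2\sin^2\beta_i-1}{\mathcal M_\infty^2(\frac53+\cos2\beta_i)+2};\tag{1.3}$$
see [6]. For small $\theta_i$ there are two admissible roots, giving the weak and the strong shock. We let $\beta_i$ be the weak root, which tends to $\arcsin(1/\mathcal M_\infty)$ as $\theta\to0$. Let $M_i$ be the Maxwellian of the state behind this shock. The normals pointing upstream are $n_1=(-\sin\beta_1,\cos\beta_1)$ and $n_2=(-\sin\beta_2,-\cos\beta_2)$. We put $\Omega_1=\Omega\cap\{x_2\ge0\}$ and $\Omega_2=\Omega\cap\{x_2\le0\}$.

We now turn to earlier work. The question of which of the two shocks is physical goes back to Prandtl. For potential flow, Elling and Liu [8] and Bae, Chen, and Feldman [1] obtained the weak shock as the limit of self-similar unsteady flows. Chen, Zhang, and Zhu [3] constructed steady Euler flows past Lipschitz wedges.

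The study of Boltzmann flow past a body was begun by Ukai and Asano [22], who treated a bounded obstacle in a slow stream. Esposito, Guo, and Marra [9] derived the incompressible Navier–Stokes flow from this problem. Dong, Ni, and Zhang [7] recently did so for a gas at rest at infinity. These flows tend to a single Maxwellian and contain no shock.

Weak planar shock profiles were constructed by Nicolaenko and Thurber [18] and by Caflisch and Nicolaenko [2]. Their positivity and stability were studied by Liu and Yu [16]. Time-dependent problems with shocks in one space variable are treated by Yu [25, 26], Wang and Yu [24], and Choe, Kang, and Kim [4].

For supersonic flow directed at a plane wall, Ukai, Yang, and Yu [23] showed that an exponential weight in space damps the fluid modes. Sakamoto, Suzuki, and Zhang [19] combined this weight with an $L^2$–$L^\infty$ argument to remove the slab symmetry. We know of no earlier existence result for (1.1).

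Our analysis relies on the estimates of Métivier and Zumbrun [17] for the planar profile, which we record in the form we need.

**Proposition 1.1** ([17]). *For small $\theta$ there is a solution $\Phi_i(z,\xi)$ of $(\xi\cdot n_i)\partial_z\Phi_i=Q(\Phi_i,\Phi_i)$ on $\mathbb R$ such that, for $k=0,1,2$,*
$$|\partial_z^k(\Phi_i-M_\infty)|\le C\theta^{k+1}e^{-c\theta|z|}e^{-|\xi|^2/3}\qquad(z\ge0).$$
*The same bound holds for $\Phi_i-M_i$ when $z\le0$.*

In [17] the bound is stated for a normal shock, in terms of its amplitude, and with any power less than one of the reference Maxwellian. Here the amplitude is comparable to $\theta$. We have taken the power $3/4$ and made a Galilean transformation along the shock.

### 1.1 Notation

We put $\langle z\rangle:=1+|z|$. For functions of $\xi$ we use
$$\|G\|:=\sup_\xi e^{|\xi|^2/3}|G(\xi)|,\qquad\|G\|_*:=\|\langle\xi\rangle^{-1}G\|.$$
Both norms are invariant under rotations and reflections. For a Maxwellian $M$, the space $H:=L^2(M^{-1}d\xi)$ has inner product $(\cdot,\cdot)$ and norm $\|\cdot\|_H$.

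Suprema are essential suprema. Kinetic equations are understood in integrated form along almost every specular trajectory. Since the wedge is convex, a trajectory is reflected at most once.

The constants $c$ and $C$, and those implicit in $\lesssim$, $\sim$, and $O(\cdot)$, depend only on $U$ and $q$. Further dependence is shown by a subscript.

### 1.2 Main results

**Theorem 1.2.** *Assume (1.2). There are positive constants $\theta_0,\sigma,\rho_0,C_0$ such that, if $\theta\le\theta_0$, problem (1.1) has a solution $F\ge0$ with*
$$\|F(x)-M_\infty\|\le C_0\theta\min\{1,e^{\sigma x_1}\}.\tag{1.4}$$
*It is the only solution satisfying $\sup_\Omega\|F-M_\infty\|\le\rho_0$ and $\sup_\Omega e^{-\sigma x_1}\|F-M_\infty\|<\infty$.*

**Theorem 1.3.** *There are numbers $z_i=O(\theta^{-1})$, $i=1,2$, such that this solution satisfies*
$$\|F(x)-\Phi_i(n_i\cdot x-z_i)\|\le C\theta\,(1+\theta^2|x|)^{-1/20}\min\{1,e^{-c\theta\,n_i\cdot x}\},\qquad x\in\Omega_i.\tag{1.5}$$

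Since $\Omega$ is a cone, $F(x/\mathrm{Kn})$ solves (1.1) with $Q$ replaced by $Q/\mathrm{Kn}$. For $x\in\Omega_i$, let $M^E(x)=M_\infty$ if $n_i\cdot x>0$, and $M^E(x)=M_i$ otherwise. Theorem 1.3 and Proposition 1.1 give the hydrodynamic limit at a fixed wedge angle.

**Corollary 1.4.** *For every $\mathrm{Kn}>0$ and $x\in\Omega_i$,*
$$\|F(x/\mathrm{Kn})-M^E(x)\|\le C\theta\Big\{\Big(\frac{\mathrm{Kn}}{\theta^2|x|}\Big)^{1/20}+e^{-c\theta|n_i\cdot x|/\mathrm{Kn}}\Big\}.$$

We do not claim that the exponent $1/20$ is sharp. The uniqueness is local, so it does not exclude large solutions containing a strong shock.

The main difficulty is that no fixed Maxwellian approximates $F$ at infinity. Moreover, $x_1$ is not a time variable, because molecules also move upstream. We first truncate the nonlinearity, as in center manifold theory, and solve the problem with the weight of [23, 19]. This handles the tip, but permits exponential growth downstream.

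To exclude that growth, we show that five moments determine the solution up to a small error and satisfy parabolic equations. We estimate them pointwise, in the spirit of Liu [15], using an exponential weight ahead of the shock as in [20]. As in [26], the formation of the shock layer is described by the Burgers equation.

Section 2 introduces the truncated problem. Section 3 contains local estimates, the moment equations, and the Burgers approximation. Section 4 treats the linearized kinetic and parabolic problems. The truncated problem is solved in Section 5, and the main theorems are proved in Section 6.

## 2. Reformulation

Let $\Pi G(\xi)$ be the point of the interval $[-\theta^{1/2}e^{-|\xi|^2/3},\theta^{1/2}e^{-|\xi|^2/3}]$ nearest to $G(\xi)$. We consider
$$\xi\cdot\nabla F=\mathcal Q(F):=2Q(M_\infty,F-M_\infty)+Q\big(\Pi(F-M_\infty),\Pi(F-M_\infty)\big)\tag{2.1}$$
with the boundary condition (1.1b). Note that $\mathcal Q(F)=Q(F,F)$ when $\|F-M_\infty\|\le\theta^{1/2}$.

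**Theorem 2.1.** *There are $\gamma_0,\sigma_0\in(0,1)$ with the following property. If $0<\sigma\le\sigma_0$ and $\theta$ is small depending on $\sigma$, then (2.1), (1.1b) has a solution with*
$$\|F(x)-M_\infty\|\le C_\sigma\theta\,e^{\sigma(x_1-\gamma_0|x_2|)}.\tag{2.2}$$

**Theorem 2.2.** *There is $\sigma\in(0,\sigma_0]$ such that, for small $\theta$, this solution satisfies (1.5) with some $z_i=O(\theta^{-1})$.*

These two theorems and Proposition 1.1 give (1.4). Hence the truncation is inactive and $F$ solves (1.1). Only nonnegativity and uniqueness then remain, and they are shown in Section 6.3.

## 3. Preliminaries

### 3.1 The collision operator and local estimates

Let the parameters of $M=M[\rho,\mathfrak u,T]$ range over a small compact neighbourhood of those of $M_\infty$. All estimates below are uniform in $M$. Put $L:=2Q(M,\cdot)$, and let $P$ be the orthogonal projection of $H$ onto $\mathcal N:=\operatorname{span}\{M,\xi_1M,\xi_2M,\xi_3M,|\xi|^2M\}$.

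**Proposition 3.1.**

(i) *We have $L=-\nu+K$, where $\nu\sim\langle\xi\rangle$, $K=K^+-K^-$ is compact on $H$, and $K^+=2Q^+(M,\cdot)$. The operator $L$ is self-adjoint on the domain $\{\nu G\in H\}$, its null space is $\mathcal N$, and $-(LG,G)\ge c\|\nu^{1/2}(I-P)G\|_H^2$.*

(ii) *The weighted kernels $\tilde K^\pm:=e^{(|\xi|^2-|\xi'|^2)/3}K^\pm(\xi,\xi')$ satisfy*
$$0\le\tilde K^\pm\lesssim|\xi-\xi'|^{-1}e^{-c|\xi-\xi'|^2},\qquad\int\tilde K^\pm d\xi'\lesssim\langle\xi\rangle^{-1}.$$

(iii) *We have $\|Q^\pm(F,G)\|_*\lesssim\|F\|\|G\|$, $PQ(F,G)=0$, and $\|\langle\xi\rangle^kG\|_H\le C_k\|G\|$.*

(iv) *The eigenvalues of $P(\xi\cdot e)P$ on $\mathcal N$ are $\mathfrak u\cdot e$, with multiplicity three, and $\mathfrak u\cdot e\pm\sqrt{5T/3}\,|e|$.*

*Proof.* For (i) and (iv), see [10, Chapter 3] and [5].

For (ii), put $A=|\xi-\xi'|$ and $B=(|\xi-\mathfrak u|^2-|\xi'-\mathfrak u|^2)/A$. Grad's formulas [10] give
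$$\tilde K^\pm\lesssim(A+A^{-1})\exp\Big(-\frac{A^2+B^2}{8T}+\Big(\frac13-\frac1{4T}\Big)AB+CA\Big)\lesssim A^{-1}e^{-c(A^2+B^2)},$$
since $T$ is close to $1$. Integration in polar coordinates about $\xi$ gives the second bound.

Property (iii) follows from conservation of mass, momentum, and energy in collisions, and from $T>3/4$. ∎

The next lemma is a local form of the $L^2$–$L^\infty$ argument of Guo [12]. The use of a second Gaussian weight for the $L^\infty$ norm follows [13].

**Lemma 3.2.** *Let $\mathcal O=\Omega$ or $\mathbb R^2$, and let $0\le\iota\le1$. For every $\delta>0$ there are $R$ and $C_\delta$ with the following property. If $G$ is a bounded solution of $\xi\cdot\nabla G+\nu G-\iota KG=S$ in $B:=\mathcal O\cap B_R(x_0)$, with specular reflection on $\partial\mathcal O$, then*
$$\sup_{\mathcal O\cap B_2(x_0)}\|G\|\le\delta\sup_B\|G\|+C\sup_B\|S\|_*+C_\delta\|G\|_{L^2(B;H)}.$$

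*Proof.* Let $(X(\tau),\Xi(\tau))$ be the backward trajectory from $(x,\xi)$, and set
$$\mathcal S_lN:=\int_0^{l/\langle\xi\rangle}e^{-\int_0^\tau\nu(\Xi)}N(X(\tau),\Xi(\tau))\,d\tau.$$
Then $\|\mathcal S_lN\|\lesssim\sup\|N\|_*$. With $R=2l+2$, we have in $\mathcal O\cap B_{l+2}(x_0)$
$$G=\mathcal S_l(\iota KG+S)+O\big(e^{-cl}\sup_B\|G\|\big).\tag{3.1}$$
Take $l$ large and iterate (3.1) once. It remains to estimate $\mathcal S_lK\mathcal S_lKG$.

Restrict both kernels to $|\xi|,|\xi'|\le n$ and $|\xi-\xi'|\ge1/n$, where they are bounded. Restrict the inner time integral to $\tau\ge1/n$. By Proposition 3.1 (ii), the error is $o(1)\sup_B\|G\|$ as $n\to\infty$. The remaining term is at most
$$C_n\sup_{x'}\int_{|\xi'|\le n}\int_{1/n\le\tau\le l/\langle\xi'\rangle}\|G(X(\tau;x',\xi'))\|_H\,d\tau\,d\xi'.$$
The point $X$ is either $x'-\tau(\xi_1',\xi_2')$ or its mirror image in the line containing one of the faces. Each of these three maps of $(\xi_1',\xi_2')$ is injective, with Jacobian of modulus $\tau^2$. Changing variables bounds the term by $C_{n,l}\|G\|_{L^2(B;H)}$. ∎

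A compactness argument of the kind used in [21] shows that solutions are locally close to constant fluid states.

**Lemma 3.3.** *For every $\delta>0$ there are $R$ and $C_\delta$ such that each bounded solution of $\xi\cdot\nabla G-LG=S$ in $B_R\subset\mathbb R^2$ satisfies*
$$\min_{G_*\in\mathcal N}\sup_{B_2}\|G-G_*\|\le\delta\sup_{B_R}\|G\|+C_\delta\sup_{B_R}\|S\|_*.$$

*Proof.* Otherwise there are solutions $G_n$ in $B_n$ with $\sup\|G_n\|=1$ and $\sup\|S_n\|_*\le1/n$, for which the left side exceeds $\delta$. Along a subsequence the Maxwellians converge. Replacing them by their limit changes $S_n$ and the left side by $o(1)$, so we may take $M$ fixed. Along a further subsequence, $G_n$ converges weakly-$*$ to a bounded solution $G$ of $\xi\cdot\nabla G=LG$ in $\mathbb R^2$.

For $k\in\mathbb R^2\setminus\{0\}$, the operator $i\xi\cdot k+L$ from $\{\nu f\in H\}$ to $H$ is a compact perturbation of an isomorphism. It is injective: an element $f$ of its kernel lies in $\mathcal N$, and then $(\xi\cdot k)f=0$. It therefore has an inverse, smooth in $k$. Hence the Fourier transform of $G$ is supported at the origin. Since $G$ is bounded, it is independent of $x$, and so $G\in\mathcal N$.

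The averaging lemma [11], Proposition 3.1 (ii), and dominated convergence give $K(G_n-G)\to0$ in $L^2_{\rm loc}(\mathbb R^2;H)$. By (3.1) with arbitrary $l$, also $G_n-G\to0$ in this space. Lemma 3.2 now gives $\sup_{B_2}\|G_n-G\|\to0$, a contradiction. ∎

### 3.2 Characteristic modes

In Sections 3.2, 3.3, 4.2, 4.3, 6.1, and 6.2, we rotate $x$ and $\xi$ so that the upper face is the positive first axis, and we take $M=M_1$. Its bulk velocity is then parallel to this axis. Let $\mathcal M_1$ be its Mach number, and put
$$s:=\tan(\beta_1-\theta_1),\qquad\lambda:=(\mathcal M_1^2-1)^{-1/2}.$$

By Proposition 3.1 (iv), $P\xi_1P$ is positive definite on $\mathcal N$. The eigenvalues of $P\xi_2P$ relative to it are $\lambda_\pm=\pm\lambda$ and $\lambda_1=\lambda_2=\lambda_3=0$. With $\eta_j:=\xi_2-\lambda_j\xi_1$, choose a basis $\{r_j\}$ of $\mathcal N$ such that
$$(\xi_1r_j,r_k)=\delta_{jk},\qquad P\eta_jr_j=0.$$
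We take $r_-$ to be the reflection of $r_+$ in $\xi_2$. We choose $r_1,r_2,r_3$ to diagonalize the form $(L^{-1}\xi_2r,\xi_2r')$ on their span. Then $\mu_j:=-(L^{-1}\eta_jr_j,\eta_jr_j)\sim1$. Set
$$\mu:=\mu_+,\qquad\epsilon:=(\lambda-s)/\mu.$$

We claim that $\epsilon\sim\theta$. By (1.3), the number $\mathfrak m:=\mathcal M_\infty\sin\beta_1$ satisfies $\mathfrak m-1\sim\theta$. The Rankine–Hugoniot relations give the density ratio $4\mathfrak m^2/(\mathfrak m^2+3)$ and
$$\frac{\mathcal M_1^2s^2}{1+s^2}=\frac{\mathfrak m^2+3}{5\mathfrak m^2-1},\qquad\text{whereas}\qquad\frac{\mathcal M_1^2\lambda^2}{1+\lambda^2}=1.$$
This proves the claim, and also that $\|M_\infty-M\|\sim\theta$.

Let $(t,y)$ be the rotated space coordinates multiplied by $\epsilon$. The variable $t$ measures distance along the wall. In these variables we write $\xi\cdot\nabla=\xi_1\partial_t+\xi_2\partial_y$ and
$$\zeta^\pm:=\pm y-st,\qquad\text{so that}\quad\zeta^+=\epsilon\sqrt{1+s^2}\;n_1\cdot x.$$

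There are functions $b_j,\tilde b_j$, bounded in the domain of $L$, with
$$Lb_j=\eta_jr_j,\qquad L\tilde b_j=\eta_jb_j+\mu_j\xi_1r_j.\tag{3.2}$$
Indeed, the second equation is solvable if $(b_j,\eta_jr_k)=-\mu_j\delta_{jk}$ for all $k$. When $\lambda_k=\lambda_j$, this holds by the choice of the basis. When $\lambda_k\ne\lambda_j$, we arrange it by adding a multiple of $r_k$ to $b_j$.

Let $J$ be a standard mollifier in $y$ of radius $\epsilon$. Define
$$\begin{aligned}
\mathcal V_jG&:=J\big[(G,\xi_1r_j)+\epsilon\partial_y(G,\xi_1b_j)+\epsilon^2\partial_y^2(G,\xi_1\tilde b_j)\big],\\
\mathcal B_jS&:=J\big[(S,b_j)+\epsilon\partial_y(S,\tilde b_j)\big],\\
\mathcal E_jG&:=-J\big[(G,\eta_j\tilde b_j+\mu_j\xi_1b_j)+\mu_j\epsilon\partial_y(G,\xi_1\tilde b_j)\big].
\end{aligned}$$
At $(t,y)$, each of these quantities, and each of its derivatives $(\epsilon\partial_y)^k$, is bounded by a constant times the supremum of the $\|\cdot\|_*$-norm of the argument over $|y'-y|\le\epsilon$.

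**Lemma 3.4.** *If $\epsilon\xi\cdot\nabla G-LG=\epsilon S$ and $PS=0$, then*
$$(\partial_t+\lambda_j\partial_y-\epsilon\mu_j\partial_y^2)\mathcal V_jG=\epsilon\partial_y\big(\mathcal B_jS+\epsilon\partial_y^2\mathcal E_jG\big).$$

*Proof.* Omit the index $j$ and put $\mathcal D=\partial_t+\lambda_j\partial_y$. Pairing the equation with $r$, $b$, and $\tilde b$ gives
$$\begin{aligned}
&\mathcal D(G,\xi_1r)+\partial_y(G,\eta r)=0,\\
&\mathcal D(G,\xi_1b)+\partial_y(G,\eta b)-\epsilon^{-1}(G,\eta r)=(S,b),\\
&\mathcal D(G,\xi_1\tilde b)+\partial_y(G,\eta\tilde b)-\epsilon^{-1}(G,\eta b+\mu_j\xi_1r)=(S,\tilde b).
\end{aligned}$$
Apply $J$, $\epsilon\partial_yJ$, and $\epsilon^2\partial_y^2J$ to the three lines respectively, and add. ∎

### 3.3 Approximation by the Burgers equation

Define $\phi$ by $\Phi_1(n_1\cdot x-z_1)=M+\epsilon\phi(\zeta^+)$. Put
$$\phi_\infty:=\frac{M_\infty-M}{\epsilon},\qquad\kappa:=(Q(r_+,r_+),b_+),\qquad p(z):=\frac{e^z}{1+e^z}.$$

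**Lemma 3.5.** *We have $|\kappa|\sim1$. With $h:=\mu/\kappa$, a suitable $z_1=O(\theta^{-1})$, and some $c_0\in(0,1/2]$,*
$$\|\phi_\infty-hr_+\|\lesssim\epsilon,\qquad\|\phi(z)-1_{z>0}\phi_\infty-h(p(z)-1_{z>0})r_+\|\lesssim\epsilon^{1/2}e^{-c_0|z|}.\tag{3.3}$$
*These bounds persist if $\phi$ is translated by $O(\epsilon^{1/2})$.*

*Proof.* By Proposition 1.1, the functions $\phi-1_{z>0}\phi_\infty$, $\phi'$, and $\phi''$ are $O(e^{-c|z|})$. The profile equation is
$$\epsilon(\xi_2-s\xi_1)\phi'=L\phi+\epsilon Q(\phi,\phi).$$
It gives $\|L\phi\|_*+\|L\phi'\|_*\lesssim\epsilon$ and $P(\xi_2-s\xi_1)\phi=0$.

Hence $\|(I-P)\phi\|_H\lesssim\epsilon$. Lemma 3.2, applied to a function independent of $x$, improves this to $\|(I-P)\phi\|\lesssim\epsilon$. Since $|\lambda_j-s|\sim1$ for $j\ne+$, we obtain $\phi=\psi r_++O(\epsilon)$, where $\psi:=(\phi,\xi_1r_+)$.

Using $\xi_2-s\xi_1=\eta_++\mu\epsilon\xi_1$ and (3.2), we find
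$$-\mu\epsilon\psi=(L\phi,b_+)=\epsilon(\phi',\eta_+b_+)-\epsilon\kappa\psi^2+O(\epsilon^2),\qquad(\phi',\eta_+b_+)=-\mu\psi'+O(\epsilon).$$
Thus $\psi'=\psi-(\kappa/\mu)\psi^2+O(\epsilon)$. Since $|\psi(\infty)|\sim1$, it follows that $|\kappa|\sim1$ and $\psi(\infty)=h+O(\epsilon)$.

After a bounded translation, $Y:=\psi/h$ satisfies $Y(0)=1/2$ and
$$(Y-p)'=(1-Y-p)(Y-p)+O(\epsilon).$$
The coefficient $1-Y-p$ is bounded. It is at most $-1/2$ for $z\ge C$ and at least $1/2$ for $z\le-C$. Integrating from $0$ in both directions gives $Y-p=O(\epsilon)$. The geometric mean of this bound and the exponential decay is (3.3). The last assertion follows from the bound on $\phi'$. ∎

Choose a smooth function $\varrho(y)\ge\max\{y,0\}$ with equality for $|y|\ge1$. Let $\Gamma$ solve
$$\Gamma_t+\lambda\Gamma_y=\epsilon\mu\Gamma_{yy}\quad(t>0),\qquad\Gamma(0,y)=\exp\big(\sqrt\epsilon\,\varrho(y/\sqrt\epsilon)\big).$$
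The function $1+e^{\zeta^+}$ solves the same equation. By the Hopf–Cole transformation [14], both $u:=h\Gamma_y/\Gamma$ and $\bar u:=hp(\zeta^+)$ solve
$$u_t+\lambda u_y-\epsilon\mu u_{yy}=\epsilon\kappa(u^2)_y.\tag{3.4}$$
Put
$$\chi:=\frac{\Gamma}{1+e^{\zeta^+}},\qquad d:=u-\bar u=\frac{h\chi_y}{\chi},\qquad D^\pm:=e^{-|\zeta^\pm|/2-\mu\epsilon t/8}.$$

**Lemma 3.6.** *We have $\chi\sim1$, $|d_t|\lesssim\epsilon^{-1/2}D^+$, and*
$$|\partial_y^{k+1}\chi|+|\partial_y^kd|\lesssim(\epsilon\langle t\rangle)^{-k/2}D^+,\qquad k=0,1,2.$$

*Proof.* The comparison principle gives $\chi\sim1$. Write $1+e^{\zeta^+}-\Gamma=e^{\zeta^+/2-\mu\epsilon t/4}\psi$. Then $\psi_t+s\psi_y=\epsilon\mu\psi_{yy}$. The initial value of $\psi$ is bounded, equals $e^{-|y|/2}$ for $|y|\ge\sqrt\epsilon$, and has $(k+1)$-th derivative $O(\epsilon^{-k/2})$. Hence $|\psi|\lesssim1$ and $|\partial_y^{k+1}\psi|\lesssim(\epsilon\langle t\rangle)^{-k/2}$.

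Now differentiate
$$\chi=1-\frac{e^{-\mu\epsilon t/4}\psi}{2\cosh(\zeta^+/2)},$$
and absorb powers of $\epsilon\langle t\rangle$ into $e^{-\mu\epsilon t/8}$. The bound on $d_t$ follows from (3.4). ∎

## 4. Linearized problems

### 4.1 The kinetic problem with an exponential weight

In this subsection we use the original coordinates and take $M=M_\infty$. Choose $\gamma_0\in(0,1)$ so that $Ue_1>\sqrt{5/3}\,|e|$ whenever $|e-(1,0)|\le2\gamma_0$. For $0\le\gamma\le\gamma_0$, put
$$\varpi:=e^{-\sigma(x_1-\gamma|x_2|)},\qquad[G]:=\sup_\Omega\varpi\|G\|,\qquad[S]_*:=\sup_\Omega\varpi\|S\|_*.$$

**Lemma 4.1.** *Let $\sigma$ be small, and let $\theta$ be small depending on $\sigma$. If $[S]_*<\infty$, the equation $\xi\cdot\nabla G-LG=S$ in $\Omega$, with specular reflection, has exactly one solution with $[G]<\infty$. It satisfies $[G]\le C_\sigma[S]_*$.*

*Proof.* We first prove the estimate with $L$ replaced by $-\nu+\iota K$, uniformly in $\iota\in[0,1]$. Since $\nu-\iota K=(1-\iota)\nu-\iota L$, its quadratic form dominates $c\|\nu^{1/2}(I-P)f\|_H^2$. For $|e-(1,0)|\le2\gamma_0$, Proposition 3.1 (iv) and Young's inequality give
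$$((\xi\cdot e)f,f)\ge c\|Pf\|_H^2-C\|\nu^{1/2}(I-P)f\|_H^2.$$
Therefore, for small $\sigma$,
$$((\sigma\xi\cdot e+\nu-\iota K)f,f)\ge c\sigma\|f\|_H^2.\tag{4.1}$$

Fix $x_0$ and let $\tilde\varpi:=\varpi e^{-\sigma\gamma_0|x-x_0|}$. Then $-\nabla\log\tilde\varpi=\sigma e(x)$, with $e(x)$ as in (4.1). Pair the equation with $\tilde\varpi^2G$ and integrate over $\Omega$. By specular reflection, the flux through the wall at $x$, with normal $n$, is
$$\int(\xi\cdot n)\frac{G^2}{M}\,d\xi=\frac12\int(\xi\cdot n)G^2\Big(\frac1{M(\xi)}-\frac1{M(R_x\xi)}\Big)d\xi=O(\theta)\|G(x)\|^2.$$
Here we used $M(R_x\xi)/M(\xi)=e^{O(\theta|\xi|)}$. It follows that
$$\|\tilde\varpi G\|_{L^2(\Omega;H)}\le C_\sigma\big(\theta^{1/2}[G]+[S]_*\big).$$

Apply Lemma 3.2 with $\delta=1/8$, taking $\sigma$ so small that $\varpi$ varies by a factor of at most $2$ on discs of radius $R$. The supremum over $x_0$ gives
$$[G]\le\big(\tfrac12+C_\sigma\theta^{1/2}\big)[G]+C_\sigma[S]_*,$$
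which proves the estimate.

For $\iota=0$ the problem is solved by the operator $\mathcal S_\infty$, which is bounded in these norms for small $\sigma$. The method of continuity gives existence for $\iota=1$. ∎

### 4.2 Estimates of the convolutions

We return to the variables $t\ge0$ and $y\in\mathbb R$. Fix
$$a:=\tfrac1{20},\qquad c_1:=(8\max_j\mu_j)^{-1},\qquad\alpha:=\min\{c_0/4,\,2c_1\mu\}\le\tfrac18.$$
Let $\zeta:=|y|-st=\max\{\zeta^+,\zeta^-\}$ and $\hat\zeta:=\max\{\zeta,0\}$. Note that $|\zeta|=\min\{|\zeta^+|,|\zeta^-|\}$. For a speed $V\in\{0,s+\mu\epsilon,s-\mu\epsilon\}$, put
$$\Lambda_V:=\big(1+(y-Vt)^2/\langle t\rangle\big)^{-a},\qquad w(t):=\langle t\rangle^{-a}\big(\langle t\rangle^{-1/2}+\epsilon^{1/2}\big).$$

The weight for the solution is
$$W:=\begin{cases}W_1+W_2,&\zeta\le0,\\ we^{-\alpha\zeta},&\zeta>0,\end{cases}\qquad W_1:=\langle t\rangle^{-1/2}\Lambda_0,\quad W_2:=\epsilon^{1/2}\langle t\rangle^{-a}\langle\zeta\rangle^{-1/2}.$$
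It varies by a bounded factor on unit discs. The term $W_1$ allows for diffusion waves along the wall, and $W_2$ for waves leaving the shock. We also use
$$\Sigma^\pm:=we^{-\alpha\hat\zeta}\langle\min\{\zeta^\pm,0\}\rangle^{-1-a},\qquad\ell^\pm:=\min\{1,e^{c_0\zeta^\pm}\},\qquad m_0(t):=\min\{\langle t\rangle,\epsilon^{-1}\}^{3/10}.$$

From $|y-Vt|\lesssim t+\hat\zeta$ and $st\le|y|+|\zeta|$ we get
$$\langle t\rangle^{-a}\lesssim\Lambda_V\langle\hat\zeta\rangle^{2a},\qquad\Lambda_0\lesssim\langle t\rangle^{-a}\langle\zeta\rangle^{2a}.\tag{4.2}$$
Thus $w\langle\zeta\rangle^{-1/2}\lesssim W_1+W_2\lesssim w\langle\zeta\rangle^{2a}$. Using also that $|\zeta|\le st$ where $\zeta\le0$, we obtain
$$\begin{gathered}
we^{-2\alpha|\zeta^\pm|}\lesssim\Sigma^\pm\lesssim W\lesssim\min\{W_1+W_2,\;we^{-\alpha\zeta^\pm}\},\\
\ell^\pm W\lesssim\Sigma^\pm,\qquad W^2\lesssim W_1^2+\epsilon^{1/2}(\Sigma^++\Sigma^-).
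\end{gathered}\tag{4.3}$$
Since $w\ge\langle t\rangle^{-11/20}$ and $\ell^+\ell^-\le e^{-c_0(|y|+st)}$, we further have
$$D^\pm\lesssim\epsilon^{-1/4}m_0\Sigma^\pm,\qquad\langle t\rangle^{-1}D^\pm+\ell^+\ell^-\lesssim\Sigma^\pm,\qquad m_0W\lesssim\langle t\rangle^{-a}e^{-\alpha\hat\zeta}.\tag{4.4}$$

For each speed $V$, define
$$\mathcal A_\tau N(t,y):=\int_{\mathbb R}N(t',y')e^{-c_1z^2}dz,\qquad t'=t-\tau,\quad y'=y-V\tau+\sqrt{\epsilon\tau}\,z.$$
For $V=0$, let $\pi_1=1$ and $\pi_0=0$. For $V=s\pm\mu\epsilon$, let $\pi_1=\min\{1,e^{\mp\zeta^+/2}\}$ and $\pi_0=e^{-|\zeta^+|/2}$. Finally, put
$$\mathcal IN:=\int_0^t\big(\pi_1(\epsilon/\tau)^{1/2}+\pi_0\epsilon\big)\mathcal A_\tau N\,d\tau.$$
Weights written without an argument are evaluated at $(t,y)$.

**Lemma 4.2.** *The following hold for each of the three speeds.*

(i) *For every nonincreasing $\vartheta\ge0$, we have $\pi_1\int_0^t\vartheta(\tau)\mathcal A_\tau W\,d\tau\lesssim W\int_0^t\vartheta\,d\tau$.*

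(ii) $\pi_0\int_0^t(\epsilon/\tau)^{3/4}\mathcal A_\tau W\,d\tau\lesssim\epsilon^{1/4}W$.

(iii) $\mathcal I(W^2)+\mathcal I\Sigma^-\lesssim\epsilon^{2/5}W$.

(iv) *$\mathcal I\Sigma^+\lesssim W$. If $V=0$ or $y\le0$, then $\mathcal I\Sigma^+\lesssim\epsilon^{1/4}W$.*

*Proof.* We have
$$\zeta^\pm(t',y')=\zeta^\pm+k^\pm\tau\pm\sqrt{\epsilon\tau}\,z,\qquad k^\pm:=s\mp V.$$
Here $k^-\sim1$, and $k^+$ equals $s$, $-\mu\epsilon$, or $\mu\epsilon$. For $0\le b<1$ and $l>0$, we shall use
$$\int_0^1(l+|X+kz|)^{-b}dz+\int_{\mathbb R}(l+|X+kz|)^{-b}e^{-c_1z^2}dz\le C_b(l+|X|+|k|)^{-b}.\tag{4.5}$$
For the first integral, distinguish the cases $2|k|\le l+|X|$ and $2|k|>l+|X|$. The second follows by summing over the intervals $[-n,n]$.

*Step 1: general bounds.* By (4.5) and $\Lambda_0(t',y')\le\Lambda_0(t,y')$,
$$\begin{aligned}
\mathcal A_\tau W_1&\lesssim\langle t-\tau\rangle^{-1/2}\langle t\rangle^a\big(\langle t\rangle^{1/2}+|y-V\tau|\big)^{-2a},\\
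\mathcal A_\tau W_2&\lesssim\epsilon^{1/2}\langle t-\tau\rangle^{-a}\textstyle\sum_\pm\langle\zeta^\pm+k^\pm\tau\rangle^{-1/2}.
\end{aligned}$$
In each product, the exponents of the two factors depending on $\tau$ add up to less than one. Hölder's inequality and (4.5) bound the mean over $0<\tau<r$ by $C(W_1+W_2)$, for every $r\le t$. Hence, for nonincreasing $\vartheta\ge0$,
$$\int_0^t\vartheta\,\mathcal A_\tau(W_1+W_2)\,d\tau\lesssim(W_1+W_2)\int_0^t\vartheta\,d\tau.\tag{4.6}$$

Splitting at $\tau=t/2$, we also find
$$\int_0^t\frac{\langle t-\tau\rangle^{-1/2}}{\tau^{3/4}}\,d\tau\lesssim\langle t\rangle^{-1/4},\qquad\int_0^t\frac{\langle t-\tau\rangle^{-a}\langle X+k\tau\rangle^{-1/2}}{\tau^{3/4}}\,d\tau\lesssim\langle t\rangle^{-a}|k|^{-1/4}.$$
On the upper half of the second integral we used $\langle\cdot\rangle^{-1/2}\le|\cdot|^{-1/4}$ and the Schwarz inequality. Since $|k^\pm|\ge\mu\epsilon$, the left side of (ii) is $O(\epsilon^{1/4}\pi_0w)$. This proves (ii), by (4.3).

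*Step 2: cases with exponential decay.* Choose a sign for which $k=k^\pm>0$. Suppose $0\le N\le\langle t\rangle^{-b}we^{-\alpha\zeta^\pm}$, where $b\in\{0,2/5\}$. By the choice of $\alpha$,
$$\mathcal A_\tau N\lesssim\langle t'\rangle^{-b}w(t')e^{-\alpha\zeta^\pm-\alpha k\tau/2}.$$
Since $b+\frac12+a<1$, the argument for (4.6) lets us replace $t'$ by $t$ in integrals against nonincreasing functions of $\tau$. In particular,
$$\mathcal IN\lesssim\langle t\rangle^{-b}\min\{\epsilon t,\epsilon/k\}^{1/2}\,\pi_1we^{-\alpha\zeta^\pm}.\tag{4.7}$$

If $\zeta^\pm>0$ and $k^\pm\sim1$, then $we^{-\alpha\zeta^\pm}=W$. We obtain (i) and $\mathcal IW\lesssim\epsilon^{1/2}W$. Since $W^2+\Sigma^++\Sigma^-\lesssim W$, assertions (iii) and (iv) follow.

If $V=s-\mu\epsilon$, we use the sign $+$ at every point. By (4.3), $\pi_1we^{-\alpha\zeta^+}\lesssim\pi_1^{1/4}W$. Moreover, $\pi_1\le e^{-st/2}$ for $y\le0$. This gives (i) and (iv). For (iii), apply (4.7) to
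$$W^2+\Sigma^-\lesssim\big(\langle t\rangle^{-2/5}+\epsilon^{1/2}\big)we^{-\alpha\zeta^+}.$$
The bound on $\Sigma^-$ holds because at each point one of $\zeta^\pm$ is at most $-st$.

*Step 3: the remaining cases.* These are $V=0$ with $\zeta\le0$, and $V=s+\mu\epsilon$ with $\zeta^-\le0$. In both,
$$\pi_1\langle\hat\zeta\rangle(W_1+W_2)\lesssim W.$$
Thus (4.6) proves (i). For $t\le1$, (i) implies (iii) and (iv), so let $t\ge1$.

For either sign, write $k=k^\pm$ and
$$\mathcal H(\tau):=\int\langle\zeta^\pm(t',y')\rangle^{-1-a}\langle z\rangle e^{-c_1z^2}dz.$$
We claim that
$$\int_0^t\tau^{-b}\mathcal H\,d\tau\lesssim|k|^{b-1}\langle\zeta^\pm\rangle^{-b},\qquad b=0,\tfrac12.\tag{4.8}$$
Fix $z$ and put $r=|k|\tau$. Then $\zeta^\pm(t',y')=\zeta^\pm+\operatorname{sgn}(k)(r+\beta\sqrt r)$ with $|\beta|\lesssim|z|$. On $r\ge4\beta^2$, use $r+\beta\sqrt r\sim r$ as the variable of integration, together with
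$$\int_0^\infty r^{-b}\langle X\pm r\rangle^{-1-a}dr\lesssim\langle X\rangle^{-b}.$$
The range $r\le4\beta^2$ contributes $O(\langle z\rangle^4\langle\zeta^\pm\rangle^{-1})$ to the $r$-integral. This proves (4.8).

Since $\Sigma^\pm\lesssim w\langle\zeta^\pm\rangle^{-1-a}$, the part $\tau\le t/2$ of $\mathcal I\Sigma^\pm$ is at most
$$C(\epsilon/|k|)^{1/2}\pi_1w\langle\zeta^\pm\rangle^{-1/2}+C(\epsilon/|k|)\pi_0w.\tag{4.9}$$
This is $O(\epsilon^{1/2}W)$ when $k\sim1$. By (4.6) and $W_1^2\le\langle t\rangle^{-1/2}W_1$, the part $\tau\le t/2$ of the $\pi_1$-term of $\mathcal I(W_1^2)$ is also $O(\epsilon^{1/2}W)$.

Next we show that, for $N=W_1^2$ and for $N=\Sigma^\pm$ with $k^\pm\sim1$,
$$\int_0^t\mathcal A_\tau N\,d\tau\lesssim\epsilon^{-2a}\Lambda_0\langle\hat\zeta\rangle.\tag{4.10}$$

By (4.2), $\Sigma^\pm\lesssim\Lambda_V\langle\zeta^\pm\rangle^{-1-a}$ everywhere. Since $y'-Vt'=y-Vt+\sqrt{\epsilon\tau}z$, we have $\Lambda_V(t',y')\lesssim\langle z\rangle\Lambda_V$. So for $N=\Sigma^\pm$, (4.8) bounds the integral by $C\Lambda_V$. If $V=s+\mu\epsilon$, then $\mu\epsilon t\le|y-Vt|+\hat\zeta$, whence $\Lambda_V\lesssim\epsilon^{-2a}\langle t\rangle^{-a}\langle\hat\zeta\rangle^{2a}$. Now (4.2) gives (4.10).

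For $N=W_1^2$, put $l=(\epsilon\langle t\rangle)^{1/2}\le\langle t'\rangle^{1/2}+\sqrt{\epsilon\tau}$. By (4.5),
$$\mathcal A_\tau N\lesssim\langle t'\rangle^{2a-1}(l+|y-V\tau|)^{-4a}.$$
If $V=0$, the integral is $O(\langle t\rangle^{2a}(l+|y|)^{-4a})=O(\epsilon^{-2a}\Lambda_0^2)$. If $V\sim1$, scaling and Hölder's inequality give, uniformly in $X$,
$$\int_0^\infty r^{2a-1}(l+|X+Vr|)^{-4a}dr\lesssim l^{-2a}.$$
Again (4.10) follows from (4.2).

By (4.10), (4.2), and $\frac12-2a=\frac25$, both the $\pi_0$-term of $\mathcal IN$ and the part $\tau\ge t/2$ of its $\pi_1$-term are $O(\epsilon^{2/5}W)$. Thus $\mathcal IN\lesssim\epsilon^{2/5}W$ for these $N$.

It remains to treat $\Sigma^+$ when $k^+=-\mu\epsilon$. For $\tau\ge t/2$, the inequality $\sqrt{\epsilon\tau}|z|\le\mu\epsilon\tau/2+Cz^2$ gives
$$\mathcal H(\tau)\lesssim\langle\hat\zeta\rangle\big(\langle\zeta^+\rangle+\epsilon t\big)^{-1}.$$
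Together with $\int_0^tw\lesssim tw(t)$ and (4.9), this yields
$$\mathcal I\Sigma^+\lesssim\langle\hat\zeta\rangle w\big(\pi_1\langle\zeta^+\rangle^{-1/2}+\pi_0\big)\lesssim W.$$
If $y\le0$, then $\zeta^+\le-st$, $\hat\zeta=0$, and $W\gtrsim\langle t\rangle^{-1/2-a}$. The middle expression is then $O((\langle t\rangle^{-1/2}+\epsilon^{1/2})W)$. Using this for $t\ge\epsilon^{-1/2}$, and (i) for $t\le\epsilon^{-1/2}$, we obtain (iv). Finally, (iii) follows from the last inequality of (4.3). ∎

### 4.3 Pointwise estimates for the parabolic equations

For $j\in\{1,2,3,+\}$, consider
$$(\partial_t+\lambda_j\partial_y-\epsilon\mu_j\partial_y^2)v-2\epsilon\kappa\,\delta_{j+}\partial_y(uv)=\epsilon\partial_yN,\qquad v(0)=v^0.\tag{4.11}$$
We assume that $v$ and $N$ are bounded and decay exponentially in $y$ on bounded $t$-intervals. Write $v=\mathcal G^0v^0+\mathcal GN$. For $T\in\mathbb R$ and $0<\sigma\le1$, put
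$$m(t):=m_0(t)e^{2\sigma\max\{t-T,0\}/\epsilon},\qquad I(y):=e^{-|y|/\sqrt\epsilon}+\epsilon^{1/2}e^{-c_0|y|}.$$

**Lemma 4.3.** *The following hold with constants independent of $T$, $\sigma$, and $\delta$.*

(a) *If $|v^0|\le I$, and $\int v^0dy=0$ in the case $j=+$, then $|\mathcal G^0v^0|\lesssim m_0W$.*

(b) *If $|N|\le m(W^2+\Sigma^-)$, then $|\mathcal GN|\lesssim\epsilon^{2/5}mW$.*

(c) *If $|N|\le m\Sigma^+$, then $|\mathcal GN|\lesssim mW$. If moreover $j\ne+$ or $y\le0$, then $|\mathcal GN|\lesssim\epsilon^{1/4}mW$.*

(d) *Let $\epsilon^{1/2}\le\delta\le1$ and $N=\epsilon e_{yy}$, where $|e|\le mW$ and $|\epsilon e_y|+|\epsilon^2e_{yy}|\le\delta mW$. Then $|\mathcal GN|\lesssim\delta^{1/2}mW$.*

(e) *If $|N|\le1_{t>T}\,mW$, then $|\mathcal GN|\lesssim\epsilon\sigma^{-1}mW$.*

*Proof.* Let $\Theta^V_\tau$ denote convolution with the fundamental solution of $\partial_t+V\partial_y-\epsilon\mu_j\partial_y^2$. For $k\le3$,
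$$|\partial_y^k\Theta^V_\tau N(t-\tau)|\lesssim(\epsilon\tau)^{-k/2}\mathcal A_\tau|N|.\tag{4.12}$$
For $j\ne+$, we use Duhamel's formula with $V=0$.

For $j=+$, let $\Psi:=\int_{-\infty}^yv$. Since $\kappa u=\mu\Gamma_y/\Gamma$,
$$(\partial_t+\lambda\partial_y-\epsilon\mu\partial_y^2)(\Gamma\Psi)=\epsilon\Gamma N.$$
Now $\Gamma=\chi(1+e^{\zeta^+})$, and conjugation by $e^{\zeta^+}$ changes the drift from $\lambda=s+\mu\epsilon$ to $s-\mu\epsilon$. Hence
$$\Psi=\sum_{V=s\pm\mu\epsilon}A_V\Big\{\Theta^V_t(\chi\Psi)(0)+\epsilon\int_0^t\Theta^V_\tau(\chi N)(t-\tau)\,d\tau\Big\},\tag{4.13}$$
where $A_{s+\mu\epsilon}=(1-p(\zeta^+))/\chi$ and $A_{s-\mu\epsilon}=p(\zeta^+)/\chi$. By Lemma 3.6, $|A_V|\lesssim\pi_1$ and $|\partial_yA_V|\lesssim\pi_0$.

In all cases, therefore, $|\mathcal GN|$ is bounded by $C\mathcal I|N|$, summed over the relevant speeds. Since $m$ is nondecreasing, Lemma 4.2 (iii) and (iv) give (b) and (c). For (e), use $m(t')\le m(t)e^{-2\sigma\tau/\epsilon}$ for $t'>T$, together with Lemma 4.2 (i).

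For (d) with $j=+$, write
$$\chi N=\epsilon(\chi e)_{yy}-2\epsilon\chi_ye_y-\epsilon\chi_{yy}e.$$
The last two terms are $O(\delta m\Sigma^+)$ and are covered by (c). The function $\chi e$ satisfies the same bounds as $e$, up to constants. For $j\ne+$, no such splitting is needed.

In the remaining term, we put the two derivatives either on the function or on the kernel. By (4.12), its contribution is bounded by
$$Cm\int_0^t\Big(\pi_1\min\big\{\delta(\epsilon\tau)^{-1/2},\,\epsilon^2(\epsilon\tau)^{-3/2}\big\}+\pi_0\min\{1,\epsilon/\tau\}\Big)\mathcal A_\tau W\,d\tau.$$
The first minimum has integral $4\delta^{1/2}$ over $(0,\infty)$. Lemma 4.2 (i) and (ii) prove (d).

For (a), let $0\le\varkappa\le2\alpha$. The functions $e^{\pm\varkappa y}I$ are $O(1)$ in $L^\infty$ and $O(\epsilon^{1/2})$ in $L^1$. Therefore
$$\Theta^V_tI+\Theta^V_t\big(\epsilon^{1/2}e^{-c_0|y|}\big)\lesssim\langle t\rangle^{-1/2}e^{-\varkappa|y-Vt|+\mu_j\varkappa^2\epsilon t}.$$
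For $V=0$, take $\varkappa=\alpha\langle t\rangle^{-1/2}$ if $\zeta\le0$, and $\varkappa=\alpha$ if $\zeta>0$. The right side is then $O(W)$.

For $j=+$, the zero mean gives $|\Psi(0,y)|\lesssim\epsilon^{1/2}e^{-c_0|y|}$, and hence $|\partial_y(\chi\Psi)(0)|\lesssim I$. Take $\varkappa=2\alpha$, and note that $|y-Vt|\ge\mu\epsilon t\mp\zeta^+$ for $V=s\pm\mu\epsilon$. Then (4.13) yields
$$|\mathcal G^0v^0|\lesssim\langle t\rangle^{-1/2}e^{-2\alpha|\zeta^+|-\alpha\mu\epsilon t}\lesssim m_0W.\qquad∎$$

## 5. Solvability of the truncated problem

*Proof of Theorem 2.1.* We use the notation of Section 4.1 with $\gamma=\gamma_0$. If the backward ray from $(x,\xi)$ meets the wedge at a point $x_b$ after time $\tau_b$, put
$$G_b(x,\xi):=e^{-\nu(\xi)\tau_b}\big(M_\infty(R_{x_b}\xi)-M_\infty(\xi)\big).$$
Otherwise put $G_b=0$. Then $\xi\cdot\nabla G_b+\nu G_b=0$, and $M_\infty+G_b$ satisfies (1.1b). Since $\varpi\le1$ on the wedge and $\sigma$ is small, $[G_b]\lesssim\theta$.

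Let $\mathcal T^{-1}$ be the solution operator of Lemma 4.1. It suffices to solve, for $G=F-M_\infty$,
$$G=G_b+\mathcal T^{-1}\big(KG_b+Q(\Pi G,\Pi G)\big).$$
The right side has Lipschitz constant $C_\sigma\theta^{1/2}$ in the norm $[\,\cdot\,]$. For small $\theta$ it has a fixed point, and $[G]\le C_\sigma\theta$. ∎

## 6. Stationary solutions and their asymptotic profiles

We prove Theorem 2.2 for $i=1$. The case $i=2$ follows by reflection.

The parameters are chosen in the following order. First we fix a small $\delta>0$, and take $R$ from Lemma 3.3. Next we put $\sigma=\min\{\sigma_0,1/R\}$. Finally, $\theta$ is taken small depending on $\delta$. Constants without a subscript do not depend on $\delta$.

### 6.1 Decomposition and the position of the shock

Restrict the solution of Theorem 2.1 to the quadrant $t,y\ge0$. There (2.2) gives
$$\|F-M_\infty\|\le C_\delta\epsilon\,e^{\sigma(t-\gamma_0y/2)/\epsilon}.\tag{6.1}$$
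Let a check denote the mirror image, $\check f(t,y,\xi):=f(t,-y,\xi_1,-\xi_2,\xi_3)$. Extend $F$ to $y<0$ by $F=\check F$. By (1.1b), the extension solves the equation across $y=0$, with the mirror image of $\mathcal Q$ in $y<0$. Note that $\check M=M$.

Put $\phi^+:=\phi(\zeta^+)$ and $f^+:=\phi^++d\,r_+$, and let $\phi^-$ and $f^-$ be their mirror images. Define $G$ and $g$ by
$$F=M+\epsilon(\phi^++\phi^-+G)=M+\epsilon(f^++f^-+g).$$
Lemmas 3.5 and 3.6 and the bound (6.1) give
$$\|f^\pm\|\lesssim\ell^\pm,\qquad|u|\lesssim\ell^+,\qquad\|f^+-ur_+\|+\epsilon|u_y|\lesssim\epsilon^{1/2}\ell^+,\tag{6.2}$$
$$\|g\|\le C_\delta e^{\sigma(t-\gamma_0|y|/2)/\epsilon}+Ce^{-c_0\hat\zeta}.\tag{6.3}$$

The function $G$ satisfies $\epsilon\xi\cdot\nabla G-LG=\epsilon S$ with $PS=0$, where
$$S=S^++S^-+2Q(f^+,f^-)+2Q(f^++f^-,g)+S',\qquad S^\pm:=Q(f^\pm,f^\pm)-Q(\phi^\pm,\phi^\pm).$$
The remainder $S'$ is given by
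$$\epsilon^2S'=\mathcal Q(F)-\mathcal Q(F-\epsilon g)-\epsilon Lg-2\epsilon^2Q(f^++f^-,g).$$
It equals $Q(g,g)$ wherever the truncation is inactive, and everywhere
$$\|S'\|_*\lesssim\epsilon^{-1/2}\|g\|.\tag{6.4}$$

For $j\in\{1,2,3,+\}$, set $v_j:=\mathcal V_jG-\delta_{j+}d$. Set also $v_-(t,y):=v_+(t,-y)$. Since $\epsilon|d_y|\lesssim\epsilon^{1/2}D^+$,
$$|v_j-\mathcal V_jg|\lesssim\epsilon^{1/2}(D^++D^-)\lesssim m_0W,\qquad j\ne-.\tag{6.5}$$
By Lemma 3.4, each $v_j$ is continuous up to $t=0$.

**Lemma 6.1.** *After a translation of $\phi$ by $O(\epsilon^{1/2})$, we have $|v_j(0,y)|\le C_\delta I(y)$ and $\int v_+(0,y)\,dy=0$.*

*Proof.* Since $u(0,y)=h1_{y>0}$ for $|y|\ge\sqrt\epsilon$, (3.3) gives $\|1_{y>0}\phi_\infty-f^+(0,y)\|\lesssim I(y)$. Combine this and its mirror image with (6.1) and (6.5), and let $t\to0$. We obtain
$$|v_j(0,y)|\le CI(y)+C_\delta e^{-\sigma\gamma_0|y|/2\epsilon}.$$
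This proves the pointwise bound, and shows that $\int v_+(0,y)\,dy=O(\epsilon^{1/2})$.

Now replace $\phi$ by $\phi(\cdot-X)$, keeping $u$ and $d$ fixed. The integral changes by
$$X(\phi_\infty+\check\phi_\infty,\xi_1r_+)=X(h+O(\epsilon)).$$
It therefore vanishes for some $X=O(\epsilon^{1/2})$. By Lemma 3.5, all the preceding bounds remain valid. ∎

This fixes $z_1$.

### 6.2 A priori estimate

Define
$$Z=Z(T):=\sup_{t\ge0,\;y\in\mathbb R}\frac{\|g\|}{mW}.$$
By (6.3), $Z(T)$ is finite. It is continuous in $T$, and it tends to $0$ as $T\to-\infty$.

**Proposition 6.2.** *If $\delta$ is small enough, there is a constant $C_\delta$ such that, for all small $\theta$ and all $T$, the bound $Z\le\epsilon^{-1/20}$ implies $Z\le C_\delta$.*

*Proof.* *Step 1: reduction to the moments.* We have
$$\epsilon\xi\cdot\nabla g-Lg=\epsilon S-\epsilon\xi\cdot\nabla(d\,r_++\check d\,r_-).$$
By Lemma 3.6, (6.2), (6.4), and (4.4), the $\|\cdot\|_*$-norm of the right side is bounded by
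$$C\big(\epsilon^{1/2}(D^++D^-)+\ell^+\ell^-+\epsilon^{1/2}\|g\|\big)\lesssim(1+\epsilon^{1/2}Z)mW.$$

Since $\sigma R\le1$, the weight $mW$ varies on discs of radius $R\epsilon$ by a factor independent of $\delta$. If $t\ge R\epsilon$, Lemma 3.3 provides $g_*\in\mathcal N$ such that
$$\|g-g_*\|\lesssim\Delta\,m(t)W(t,y)\quad\text{on }B_{2\epsilon}(t,y),\qquad\Delta:=\delta Z+C_\delta.$$
If $t\le R\epsilon$, the same holds with $g_*=0$, by (6.3).

By (6.5), and by the mirror symmetry when $j=-$, we have $v_j=(g_*,\xi_1r_j)+O(\Delta mW)$ for all five indices. Since $g_*$ is constant, it follows that, for almost every $t$ and for $|y'-y|\le\epsilon$,
$$\Big\|g(t,y')-\sum_kv_k(t,y)r_k\Big\|+|\epsilon\partial_y\mathcal E_jg|+|\epsilon^2\partial_y^2\mathcal E_jg|\lesssim\Delta mW.\tag{6.6}$$

Let $Z_1$ be the supremum of $|v_j|/(mW)$ over all points and all $j\in\{1,2,3,+\}$. Let $Z_\perp$ be the same supremum, with $v_+$ restricted to $y\le0$. By (6.5) and (6.6),
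$$Z_1\lesssim Z+1,\qquad Z\lesssim Z_1+\Delta.\tag{6.7}$$

*Step 2: the sources.* By Lemma 3.4 and (3.4), $v_j$ solves (4.11) with
$$N=\epsilon\partial_y^2\mathcal E_jg+\mathcal B_jS'+N_j^{\rm err}+N_j^{\rm lin},$$
where
$$\begin{aligned}
N_j^{\rm err}&:=\mathcal B_j\big(S^++S^-+2Q(f^+,f^-)\big)+\epsilon\partial_y^2\mathcal E_j(d\,r_++\check d\,r_-)-\delta_{j+}\kappa(u^2-\bar u^2),\\
N_j^{\rm lin}&:=2\mathcal B_jQ(f^++f^-,g)-2\delta_{j+}\kappa uv_+.
\end{aligned}$$
The initial value contributes at most $C_\delta mW$ to $v_j$, by Lemmas 6.1 and 4.3 (a). The first source contributes $O(\delta^{-1/2}\Delta mW)$, by (6.6) and Lemma 4.3 (d).

For $t\le T$, (4.4) gives $\epsilon\|g\|\lesssim\epsilon^{19/20}$. So the truncation is inactive there, and
$$\|S'\|_*\lesssim\epsilon^{-3/10}Z^2mW^2.$$
For $t>T$ we use (6.4). By Lemma 4.3 (b) and (e), the second source contributes
$$O\big((\epsilon^{1/10}Z^2+\epsilon^{1/2}\sigma^{-1}Z)mW\big).$$
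Since $Z\le\epsilon^{-1/20}$, these three contributions together are at most $(C_\delta+C\delta^{1/2}Z)mW$.

We have $\|S^\pm\|_*\lesssim D^\pm$ and $\epsilon|d_{yy}|\lesssim\langle t\rangle^{-1}D^+$. Hence (4.3), (4.4), and (6.2) give, for every $j$,
$$|N_j^{\rm err}|+|N_j^{\rm lin}|\lesssim(\epsilon^{-1/4}+Z)\,m(\Sigma^++\Sigma^-).$$
In the cases defining $Z_\perp$, Lemma 4.3 (b) and (c) gain a factor $\epsilon^{1/4}$. Thus
$$Z_\perp\le C_\delta+C\delta^{1/2}Z.\tag{6.8}$$

*Step 3: the shock mode.* For $j=+$ we use two cancellations. First, (3.3) gives
$$S^+=(u^2-\bar u^2)Q(r_+,r_+)+O(\epsilon^{1/2}D^+)$$
in $\|\cdot\|_*$, and Lemma 3.6 gives $\epsilon|\partial_y(u^2-\bar u^2)|\lesssim\epsilon^{1/2}D^+$. By the definition of $\kappa$,
$$\mathcal B_+S^+-\kappa(u^2-\bar u^2)=O(\epsilon^{1/2}D^+).$$
Then (4.4) yields
$$|N_+^{\rm err}|\lesssim m\Sigma^++\epsilon^{-1/4}m\Sigma^-.$$

Second, by (6.2) and (6.6),
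$$\mathcal B_+Q(f^+,g)=u\sum_kv_k\,(Q(r_+,r_k),b_+)+O(\Delta\ell^+mW).$$
The term $k=+$ equals $\kappa uv_+$ and cancels in $N_+^{\rm lin}$. The terms $k=1,2,3$ are $O(Z_\perp\ell^+mW)$, and so is the term $k=-$ when $y\ge0$. When $y\le0$, the term $k=-$ is $O(Z_1\ell^-mW)$, because $\ell^+\le\ell^-$ there. Therefore
$$|N_+^{\rm lin}|\lesssim(\Delta+Z_\perp)m\Sigma^++(Z+1)m\Sigma^-.$$

Lemma 4.3 (b), (c) and (6.8) now give $Z_1\le C_\delta+C\delta^{1/2}Z$. By (6.7), the same bound holds for $Z$. We conclude by fixing $\delta$ with $C\delta^{1/2}\le1/2$. ∎

*Proof of Theorem 2.2.* Take $\theta$ so small that $C_\delta<\epsilon^{-1/20}$. By continuity, $Z(T)\le C_\delta$ for all $T$. Now that $\delta$ is fixed, letting $T\to\infty$ and using (4.4) gives
$$\|g\|\lesssim m_0W\lesssim\langle t\rangle^{-a}e^{-\alpha\hat\zeta}.$$
In the quadrant $t,y\ge0$, it follows that
$$\|F-\Phi_1(n_1\cdot x-z_1)\|=\epsilon\|d\,r_++f^-+g\|\lesssim\epsilon\langle\epsilon t\rangle^{-a}e^{-\alpha\hat\zeta}.$$
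Since $\theta^2|x|\lesssim\epsilon t+\hat\zeta$, this proves (1.5) there.

In the rest of $\Omega_1$, we have $x_1\le0\le x_2$ and $n_1\cdot x\sim|x|$. By (2.2) and Proposition 1.1, both $F$ and $\Phi_1(n_1\cdot x-z_1)$ are within $C\theta e^{-c\theta|x|}$ of $M_\infty$. Hence (1.5) holds there as well. ∎

### 6.3 Nonnegativity and uniqueness

As explained in Section 2, $F$ solves (1.1) and satisfies (1.4) and (1.5).

Let $F_-:=\max\{-F,0\}$ and $A:=\sup_\Omega\|F_-\|$. By (1.4), $F_-$ vanishes for $|\xi|\le R_\theta$, where $R_\theta\to\infty$ as $\theta\to0$. Also $Q^-(F,F)=\nu_FF$ with $\nu_F\gtrsim\langle\xi\rangle$. Proposition 3.1 (ii) and (iii) give
$$-Q^+(F,F)\le2Q^+\big(M_\infty+|F-M_\infty|,\,F_-\big)\lesssim(1+\theta\langle\xi\rangle)e^{-|\xi|^2/3}A.$$
Integrate $\xi\cdot\nabla F+\nu_FF=Q^+(F,F)$ along the whole backward trajectory. We obtain $A\le C(R_\theta^{-1}+\theta)A$. Thus $A=0$ for small $\theta$, that is, $F\ge0$.

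Finally, let $F$ and $F'$ be two solutions in the uniqueness class of Theorem 1.2. Their difference satisfies the specular condition and
$$\xi\cdot\nabla(F-F')-2Q(M_\infty,F-F')=Q(F+F'-2M_\infty,\,F-F').$$
Lemma 4.1 with $\gamma=0$ gives $[F-F']\le C\rho_0[F-F']<\infty$. Choose $\rho_0$ with $C\rho_0<1$, and then $\theta_0$ with $C_0\theta_0\le\rho_0$. It follows that $F=F'$. This completes the proofs of Theorems 1.2 and 1.3. ∎
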